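\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}

\begin{document}
\noindent
{\Large\bf On the critical circulation for strong solvability of the
stochastic vortex equation}

\bigskip
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small{\bf Abstract.} We find the exact threshold for strong solvability of
the diffusion behind the planar Navier--Stokes equation with viscosity $\nu$
and an arbitrary finite measure $\mu$ as initial vorticity. There is a
universal constant $\alpha_c\in(69,800)$ such that the diffusion started at
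$x$ is a pathwise unique strong solution if $|\mu(\{x\})|<\alpha_c\nu$, and is
not a strong solution if $|\mu(\{x\})|>\alpha_c\nu$. At equality, strong
solvability holds for a single point vortex and can fail for other measures.
In particular, the associated McKean--Vlasov equation is strongly well posed
for every initial law whose atoms are lighter than $\alpha_c\nu$, and this
bound is optimal. The threshold comes from a spectral formula which shows that
the Lyapunov exponent of a Brownian tracer in the Lamb--Oseen vortex increases
strictly with the Reynolds number.}

\section{Introduction}\label{s1}
Let $\nu>0$, let $\mu$ be a finite signed Borel measure on $\R^2$ and let
$K(y)=y^\perp/(2\pi|y|^2)$ be the Biot--Savart kernel. The vorticity equation
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad
\omega(0)=\mu,
\end{equation}
has a unique global solution, whatever the size of $\mu$ (see
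\cite{GMO,GW,GG}). We consider the stochastic differential equation
\begin{equation}\label{SDE}
X_t=x+\int_0^tu(s,X_s)\,ds+\sqrt{2\nu}\,W_t,\qquad t\ge0,
\end{equation}
where $W$ is a planar Brownian motion. If $\mu$ is a probability measure and
the starting point is drawn from $\mu$, then \eqref{SDE} becomes the
McKean--Vlasov equation of vortex dynamics,
\begin{equation}\label{MV}
X_t=X_0+\int_0^t\big(K*\mathrm{Law}(X_s)\big)(X_s)\,ds+\sqrt{2\nu}\,W_t,
\qquad \mathrm{Law}(X_0)=\mu,
\end{equation}
which goes back to \cite{MP}. The drift is smooth for $t>0$, but in general
$u$ and $\nabla u$ are of the scaling critical sizes $t^{-1/2}$ and $t^{-1}$.

Weak solutions of \eqref{MV} exist for every initial law \cite{Zh}, and a weak
well-posedness theory in the critical class is given in \cite{RZZ}. Strong
existence and pathwise uniqueness have been obtained under regularity
assumptions on $\mu$. They hold for data of finite entropy with a moment
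\cite{FHM}, for densities in $L^4$ \cite{BRZ}, and for data in subcritical
Besov spaces, including $L^{1+\varepsilon}$ (see \cite{HRZ}, and \cite{CJM}
for a localized kernel). In the other direction, Luo and Zhao \cite{LZ}
recently constructed self-similar critical drifts for which uniqueness in law
holds while strong existence fails at large amplitude. This leaves the problem
of deciding for which data in the natural class for \eqref{NS}, namely all
finite measures, the equations \eqref{SDE} and \eqref{MV} are strongly
solvable.

We show that the answer is governed by one universal number $\alpha_c$, with
$69<\alpha_c<800$. Equation \eqref{SDE} has a unique weak solution from every
$x\in\R^2$, and
\begin{align*}
|\mu(\{x\})|<\alpha_c\nu\quad&\Longrightarrow\quad
\text{the solution is strong and pathwise unique},\\
|\mu(\{x\})|>\alpha_c\nu\quad&\Longrightarrow\quad
\text{the law of $X_t$ given $W$ has no atoms for $t>0$}
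\end{align*}
(see Theorem \ref{main}). For the Lamb--Oseen vortex $\mu=\Gamma\delta_x$,
strong solvability from $x$ holds if and only if $|\Gamma|\le\alpha_c\nu$.
The corresponding statement for \eqref{MV} is Theorem \ref{mainMV}. It
includes strong well-posedness for all atomless laws at every viscosity, and
for all laws if $\nu\ge1/69$.

Near a point $x$, the velocity in self-similar variables approaches the Oseen
profile with Reynolds number $\alpha=\mu(\{x\})/\nu$. In this profile
infinitesimal displacements grow like $t^{\lambda(\alpha)}$, and
$\lambda(\alpha)$ has to be compared with the diffusive exponent $1/2$. The
central step is to show that $\lambda$ crosses this level exactly once on
$(0,\infty)$. Lyapunov exponents of noisy shear flows have been studied in
asymptotic regimes in \cite{BG,CE,Bax23}, but asymptotics cannot give such a
statement. We prove in Section \ref{s3} that
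\begin{equation}\label{formula}
\lambda(\alpha)=\int\frac{\alpha^2}{1+\alpha^2a^2}\,\vartheta(da),
\qquad\alpha\in\R,
\end{equation}
with a finite positive measure $\vartheta$ that does not depend on $\alpha$.
We start from Khasminskii's formula \cite{Kh} and the usual three-term
recursion for angular Fourier coefficients (cf.\ \cite{Ri}). The point is that
a weight $1/n$ on the $n$-th coefficient makes the noise and the shear
symmetric at the same time. Formula \eqref{formula} resembles the
representation of effective diffusivities in \cite{AM}.

In Section \ref{s4} we pass from the exponent to strong solvability. That a
positive exponent of the rescaled flow obstructs strong solutions is the
mechanism of \cite{LZ}, which is the work closest to ours. The use of small
powers of the distance as Lyapunov functions comes from \cite{BS}. The
classification of nondegenerate two-point motions on compact manifolds by the
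sign of the exponent is in \cite{Bax91}, and the use of contraction in the far
field is as in \cite{FGS}. We give the proofs in full, because our state space
is not compact and our equation is only asymptotically autonomous.
Section \ref{s2} contains the general tools, and Section \ref{s5} the
application to \eqref{NS}.

Two points are not settled here. We do not compute $\alpha_c$ beyond the
bounds above. At an atom of mass exactly $\alpha_c\nu$ we show that the answer
depends on the rest of $\mu$ (Proposition \ref{rings}), but we give no general
criterion for this case.

\section{Preliminaries and the rescaled equation}\label{s2}
We write $|\cdot|$ for Euclidean and operator norms, $B_R$ for the open ball
of radius $R$ around $0$, and $\|\mu\|$ for the total variation. The letter
$c$ denotes positive constants that may change from line to line. Replacing
$\omega(t)$, $X_t$, $\mu$ by $\nu^{-1}\omega(t/\nu)$, $X_{t/\nu}$, $\mu/\nu$,
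we take $\nu=1$ in all proofs. The Oseen profile is
\[
v(y):=\Omega(|y|)\,y^\perp,\qquad \Omega(r):=\frac{1-e^{-r^2/4}}{2\pi r^2}.
\]
It is smooth, and it vanishes at infinity together with its derivatives. The
velocity in \eqref{NS} for $\mu=\alpha\delta_0$ is
$\alpha t^{-1/2}v(y/\sqrt t)$.

\subsection{Weak solutions from a given point}
Fix $x\in\R^2$. Until Section \ref{s5}, the drift in \eqref{SDE} is any field
of the form $u(t,y)=t^{-1/2}U(\log t,(y-x)/\sqrt t)$ that satisfies the
following condition.

\medskip
{\bf (H1)} $U:\R\times\R^2\to\R^2$ is continuous and of class $C^2$ in the
space variable, and $|U|,|\nabla U|,|\nabla^2U|\le M$ for some $M\ge1$.
\medskip

For a weak solution $(X,W)$ and $\tau\in\R$, put
\[
\xi_\tau:=e^{-\tau/2}(X_{e^\tau}-x),\qquad
\eta_\tau:=\sqrt2\,e^{-\tau/2}W_{e^\tau},
\]
and let $\F_\tau$ be the $\sigma$-field of the underlying filtration at time
$e^\tau$. Then $\eta$ is a stationary Ornstein--Uhlenbeck process and
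\begin{equation}\label{resc}
d\xi_\tau=\big(U(\tau,\xi_\tau)-\tfrac12\xi_\tau\big)\,d\tau
+\sqrt2\,d\widetilde W_\tau,
\end{equation}
where $\widetilde W_\tau-\widetilde W_\sigma
=\int_{e^\sigma}^{e^\tau}s^{-1/2}dW_s$ are Brownian increments. By
\eqref{SDE},
\begin{equation}\label{tube}
|\xi_\tau-\eta_\tau|\le2M,\qquad\tau\in\R.
\end{equation}
The noise in \eqref{resc} is additive and the drift is Lipschitz. Hence
\eqref{resc} is solved path by path by a flow of homeomorphisms
$\Phi_{\sigma,\tau}$, $\sigma\le\tau$. Every solution satisfies
\begin{equation}\label{growth}
|\xi_\tau|\le e^{-(\tau-\sigma)/2}|\xi_\sigma|+2M+|N_{\sigma,\tau}|,\qquad
N_{\sigma,\tau}:=\sqrt2\int_\sigma^\tau e^{-(\tau-s)/2}d\widetilde W_s .
\end{equation}
The vector $N_{\sigma,\tau}$ is independent of $\F_\sigma$ and centered
Gaussian with covariance at most $2I$. In particular
$\EE|N_{\sigma,\tau}|\le2$. Let $P_\tau(y,\cdot)$ be the law of
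$\Phi_{\tau,\tau+1}(y)$, and let $P^0(y,\cdot)$ be the corresponding Gaussian
law for $U=0$.

\begin{lemma}\label{ac}
There is $c=c(M)$ such that for all $\tau$, $y$ and Borel sets $A$,
\[
c^{-1}P^0(y,A)^2\le P_\tau(y,A)\le c\,P^0(y,A)^{1/2}.
\]
\end{lemma}
\begin{proof}
The Girsanov density $Z$ on $[\tau,\tau+1]$ satisfies
$\EE Z^2\le e^{M^2/2}$ and $\EE Z^{-1}\le e^{M^2/2}$ under the law for $U=0$.
Both bounds follow from the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{weak}
Under {\bf (H1)}, equation \eqref{SDE} has a weak solution, and the law of
$(X,W)$ is unique.
\end{prop}
\begin{proof}
Let $X^n$ solve the equation with drift $u1_{\{t\ge1/n\}}$. The increment of
$X^n-\sqrt2W$ over $[s,t]$ is at most $2M(\sqrt t-\sqrt s)$, so $(X^n,W)$ is
tight. Every limit point is a weak solution, by continuity of $u$ and
dominated convergence.

Let $\rho_\tau,\rho'_\tau$ be the laws of $\xi_\tau$ for two weak solutions.
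The distance $d_\tau:=\sup_A(\rho_\tau(A)-\rho'_\tau(A))$ is nonincreasing in
$\tau$. Suppose that $d:=d_{\tau_0}>0$. By \eqref{tube} there is $R$ such that
all $\rho_\tau,\rho'_\tau$ give mass at most $d/2$ to $B_R^c$. For any $A$,
one of $A$, $A^c$ contains half the area of $B_1$. So Lemma \ref{ac} gives
$\varepsilon>0$ with
\[
P_\tau(y,A)-P_\tau(y',A)=1-P_\tau(y,A^c)-P_\tau(y',A)\le1-\varepsilon,
\qquad y,y'\in B_R.
\]
For $\tau\le\tau_0$, write the Jordan decomposition as
$\rho_\tau-\rho'_\tau=d_\tau(\rho^+-\rho^-)$ with probability measures
$\rho^\pm$. Since $d_\tau\rho^+\le\rho_\tau$ and $d_\tau\rho^-\le\rho'_\tau$,
we have $\rho^\pm(B_R)\ge1/2$. Therefore
$d_{\tau+1}\le(1-\varepsilon/4)d_\tau$. Iterating from $\tau_0-n$ and letting
$n\to\infty$ gives $d=0$, a contradiction. Thus $\rho_\tau$ is unique for
every $\tau$. The flow then determines the law of $X$, and $W$ is a function
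of $X$ by \eqref{SDE}.
\end{proof}

\begin{remark}\label{YW}
If $X$ is a measurable function of $W$ for one solution, then by Proposition
\ref{weak} it is the same function of $W$ for every solution, and pathwise
uniqueness holds. Conversely, pathwise uniqueness yields a strong solution by
the Yamada--Watanabe theorem \cite[Section 5.3.D]{KS}. We call \eqref{SDE}
\emph{strongly solvable} if these equivalent properties hold.
\end{remark}

\subsection{The two-point motion}
A two-point motion is a pair $\xi\ne\xi'$ of solutions of \eqref{resc} with
the same noise. Put
\[
D:=|\xi'-\xi|,\qquad w:=(\xi'-\xi)/D,\qquad Y:=-\log D,\qquad L:=M+\tfrac12.
\]
The difference $\xi'-\xi$ is of class $C^1$, and
\begin{equation}\label{Ylip}
|\dot Y_\tau|\le L,\qquad
\dot Y_\tau\ge\tfrac12-\sup_{y\in[\xi_\tau,\xi'_\tau]}|\nabla U(\tau,y)|.
\end{equation}
For the weak solution of \eqref{SDE}, let $\rho_\tau$ be the law of $\xi_\tau$
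and $\kappa_\tau$ its conditional law given $W$. Let $\PP^\sigma$ be the law
of the two-point motion started at time $\sigma$ from
$\rho_\sigma\otimes\rho_\sigma$, independently of the noise.

\begin{lemma}\label{pull}
Let $a>0$. Then $\PP^\sigma(D_\sigma<a)\le c(M)\,a$. Moreover, for $\tau\in\R$
and any sequence $\sigma_j\downarrow-\infty$,
\[
\EE\big[(\kappa_\tau\otimes\kappa_\tau)\{|y-y'|<a\}\big]
\le\liminf_{j\to\infty}\PP^{\sigma_j}(D_\tau<a).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{ac}, $\rho_\sigma$ gives mass at most $ca$ to every disc of
radius $a$. This proves the first claim. Let $\mathcal G_\sigma$ be generated
by the increments of $W$ after time $e^\sigma$. It is independent of
$\xi_\sigma$, so the law of $\xi_\tau$ given $\mathcal G_\sigma$ is
$\kappa^\sigma_\tau:=(\Phi_{\sigma,\tau})_*\rho_\sigma$. The $\sigma$-fields
$\mathcal G_{\sigma_j}$ increase to the one generated by $W$. By martingale
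convergence, $\kappa^{\sigma_j}_\tau\to\kappa_\tau$ weakly a.s. Finally,
$\EE[\kappa_\tau^\sigma\otimes\kappa_\tau^\sigma]$ is the law of
$(\xi_\tau,\xi'_\tau)$ under $\PP^\sigma$, and $\{|y-y'|<a\}$ is open.
\end{proof}

\begin{lemma}\label{lin}
Let $U$ and $\alpha v$ satisfy {\bf (H1)}, and let $(\xi,\xi')$ be a two-point
motion on $[\sigma,\sigma+T]$. Let $J$ be the derivative at $\xi_\sigma$ of
the flow over this interval with $\alpha v$ in place of $U$ and the same
noise. Put
\[
\varepsilon_*:=\sup_{\sigma\le s\le\sigma+T}
\big(|U-\alpha v|+|\nabla U-\alpha\nabla v|\big)(s,\xi_s).
\]
Then
\[
\Big|Y_{\sigma+T}-Y_\sigma+\log|Jw_\sigma|\Big|
+\Big|w_{\sigma+T}-\frac{Jw_\sigma}{|Jw_\sigma|}\Big|
\le c(M,T)\,(D_\sigma+\varepsilon_*).
\]
\end{lemma}
\begin{proof}
Let $\bar\xi$ be the trajectory for $\alpha v$ that starts at $\xi_\sigma$.
Gronwall's lemma gives $|\xi_s-\bar\xi_s|\le c\varepsilon_*$. The vector
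$\zeta_s:=(\xi'_s-\xi_s)/D_\sigma$ solves $\dot\zeta=(A_s-\frac12)\zeta$,
where $A_s$ is the average of $\nabla U(s,\cdot)$ over $[\xi_s,\xi'_s]$. We
have $|A_s-\alpha\nabla v(\bar\xi_s)|\le c(D_\sigma+\varepsilon_*)$. By
Gronwall's lemma again,
$|\zeta_{\sigma+T}-Jw_\sigma|\le c(D_\sigma+\varepsilon_*)$. Both vectors have
length at least $e^{-LT}$, and the claim follows.
\end{proof}

\section{The Lyapunov exponent of the Oseen profile}\label{s3}
In this section $U\equiv\alpha v$. For $y\in\R^2$ and a unit vector $w$, let
\[
\xi_\tau:=\Phi_{0,\tau}(y),\qquad\zeta_\tau:=\nabla\Phi_{0,\tau}(y)\,w,\qquad
F_T(y,w):=\EE\log|\zeta_T|.
\]
The function $F_T$ is continuous. Put
\begin{equation}\label{b}
b(r):=-\tfrac12r\,\Omega'(r)=\frac{k(r^2/4)}{2\pi r^2},\qquad
k(s):=1-(1+s)e^{-s}.
\end{equation}
Then $b$ is bounded and $0<b(r)\le1/(2\pi r^2)$.

\subsection{The angular process}
Let $y\ne0$ and write $\xi_\tau$ in polar coordinates $(r_\tau,\theta_\tau)$.
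With independent Brownian motions $\beta^1,\beta^2$,
\[
dr=\big(\tfrac1r-\tfrac r2\big)d\tau+\sqrt2\,d\beta^1,\qquad
d\theta=\alpha\Omega(r)\,d\tau+\tfrac{\sqrt2}{r}\,d\beta^2.
\]
So $r$ is distributed as the modulus of a planar Ornstein--Uhlenbeck process.
It never vanishes, and its invariant law is
$m(dr):=\frac r2e^{-r^2/4}dr$. With $n=\xi/r$,
\[
\dot\zeta=\alpha\Omega(r)\,\zeta^\perp-2\alpha b(r)(n\cdot\zeta)\,n^\perp
-\tfrac12\zeta .
\]
Let $\varphi\in\R/\pi\Z$ be the angle from $\xi$ to $\zeta$. Then
\begin{gather}
d\varphi=-2\alpha b(r)\cos^2\!\varphi\,d\tau-\tfrac{\sqrt2}r\,d\beta^2,
\label{angle}\\
\tfrac{d}{d\tau}\log|\zeta|=Q(r,\varphi)-\tfrac12,\qquad
Q(r,\varphi):=-\alpha b(r)\sin2\varphi.\label{Q}
\end{gather}
Thus $(r,\varphi)$ is a diffusion with generator
\[
\mathcal L=\mathcal L_0+r^{-2}\partial_\varphi^2
-2\alpha b\cos^2\!\varphi\,\partial_\varphi,\qquad
\mathcal L_0:=\partial_r^2+\big(\tfrac1r-\tfrac r2\big)\partial_r .
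\]

\begin{lemma}\label{corr}
The process $(r,\varphi)$ has a unique invariant law $\Pi$. Put
$\lambda(\alpha):=\int Q\,d\Pi$ and $\Lambda:=\lambda(\alpha)-\frac12$. There
are $c_0=c_0(\alpha)\ge1$ and a continuous function $\psi$ such that for all
$T\ge0$, $y\in\R^2$ and unit vectors $w,w'$:
\begin{itemize}
\item[(i)] $|F_T(y,w)-\Lambda T|\le c_0(1+|y|)$ and
$|\psi(y,w)|\le c_0(1+|y|)$;
\item[(ii)] $F_T(y,w)=\Lambda T+\psi(y,w)
-\EE\,\psi(\xi_T,\zeta_T/|\zeta_T|)$;
\item[(iii)] $|\psi(y,w)-\psi(y,w')|\le c_0|w-w'|$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\EE r_1\le e^{-1/2}r_0+2$. For every $R$, the probability that
$r_{1/2}\in[1,2]$ is bounded below for $r_0\le R$. The process killed on
leaving $(\frac12,3)\times\R/\pi\Z$ is uniformly elliptic with smooth
coefficients, so it has a positive continuous transition density. Hence the
time-one transition probabilities from $\{r\le R\}$ dominate a common nonzero
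measure. These are the drift and minorization hypotheses of Harris' theorem
\cite[Theorem 1.2]{HM}. It gives a unique invariant law and, as $Q$ is
bounded,
\[
|\EE\,Q(r_\tau,\varphi_\tau)-\lambda(\alpha)|\le c\,e^{-\tau/c}(1+r_0).
\]
By \eqref{Q}, $F_T-\Lambda T$ is the integral of
$\EE\,Q(r_\tau,\varphi_\tau)-\lambda(\alpha)$ over $[0,T]$. So it converges to
a function $\psi$, uniformly for bounded $y\neq0$, and (i) holds. Both
statements extend to $y=0$ by continuity of $F_T$. Letting $S\to\infty$ in
$F_{T+S}(y,w)=F_T(y,w)+\EE F_S(\xi_T,\zeta_T/|\zeta_T|)$ gives (ii).

For (iii) we may assume $\alpha\ne0$ and $y\ne0$. Run two solutions of
\eqref{angle} along the same radial path. Use independent angular noises until
their meeting time $\hat\tau$, and the same noise afterwards. Before
$\hat\tau$, their difference $\delta\in(0,\pi)$ satisfies
$d\delta=a_\tau r^{-2}d\tau+2r^{-1}d\beta$, with $|a_\tau|\le|\alpha|$ and a
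Brownian motion $\beta$. Define $g\in C^2[0,\pi]$ by $g(0)=0$ and
\[
g'(\delta)=\operatorname{sign}(\tfrac\pi2-\delta)\,|\alpha|^{-1}
\big(e^{|\alpha||\pi/2-\delta|/2}-1\big).
\]
Then $g\ge0$, $g(\pi)=0$ and $2g''+|\alpha||g'|=-1$. By It\^o's formula,
\[
\EE\int_0^{\hat\tau}r_\tau^{-2}\,d\tau\le g(\delta_0)\le c|w-w'|.
\]
Since $|Q|\le|\alpha|r^{-2}$, we get $|F_T(y,w)-F_T(y,w')|\le c|w-w'|$
uniformly in $T$.
\end{proof}

\subsection{The spectral formula and the critical value}
For $n\ge1$, let $\HH_n$ be the Hilbert space of complex functions in
$H^1_{loc}(0,\infty)$ of finite norm for the inner product
\[
\E_n(f,g):=\frac1n\int\Big(f'\bar g'+\frac{4n^2}{r^2}f\bar g\Big)dm.
\]
Choose smooth cutoffs $0\le\chi_j\le1$ with $\chi_j=1$ on $[1/j,j]$, support
in $[1/(2j),2j]$, and $|\chi_j'|\le c/r$. Then $\chi_jf\to f$ in $\HH_n$, so
$C_0^\infty(0,\infty)$ is dense. Also $\sup_j\int|\chi_j'|^2dm<\infty$.

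Let $\HH:=\bigoplus_{n\ge1}\HH_n$, with inner product $\E$. For $f,g\in\HH$,
with the convention $f_0=g_0=0$, define
\[
\B(f,g):=\sum_{n\ge1}\int b\,(f_n-f_{n-1})\overline{(g_n-g_{n-1})}\,dm,
\qquad\ell(g):=\int b\,\bar g_1\,dm .
\]
By \eqref{b} and the Cauchy--Schwarz inequality,
\begin{equation}\label{bounds}
0\le\B(g,g)\le\frac{\E(g,g)}{2\pi},\qquad
|\ell(g)|^2\le\E(g,g)\int\frac{b^2r^2}{4}\,dm .
\end{equation}
Hence $\B(f,g)=\E(Sf,g)$ for a bounded self-adjoint operator $S\ge0$, and
$\ell(g)=\E(h,g)$ for some $h\in\HH\setminus\{0\}$. Let $\vartheta$ be the
spectral measure of $S$ at $h$. None of these objects depends on $\alpha$.

\begin{thm}\label{spec}
Formula \eqref{formula} holds. In particular, $\lambda$ is even and
continuous, and it is strictly increasing on $[0,\infty)$.
\end{thm}
\begin{proof}
Put $z:=-e^{2i\varphi}$. Then $4\cos^2\varphi=2-z-\bar z$ and
$Q=\alpha b\operatorname{Im}z$. For $g\in C_0^\infty(0,\infty)$ and $n\ge1$,
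\[
\mathcal L(gz^n)=\big(\mathcal L_0g-4n^2r^{-2}g\big)z^n
-i\alpha n\,b\,g\,(2z^n-z^{n+1}-z^{n-1}).
\]
This function has $\Pi$-integral zero. For $n\ge1$, let $f_n(r)$ be the
conditional expectation of $z^n$ given $r$ under $\Pi$, so that $|f_n|\le1$.
We keep the convention $f_0=0$. The $r$-marginal of $\Pi$ is $m$, and
$\mathcal L_0$ is symmetric with respect to $m$. Therefore
\begin{equation}\label{rec}
\frac1n\Big(-\mathcal L_0+\frac{4n^2}{r^2}\Big)f_n
+i\alpha b\,(2f_n-f_{n+1}-f_{n-1})=i\alpha b\,1_{\{n=1\}}
\end{equation}
in the sense of distributions. In particular
$f_n\in W^{2,\infty}_{loc}(0,\infty)$.

We claim that $f=(f_n)_{n\ge1}\in\HH$. Test \eqref{rec} with
$\chi_j^2\bar f_n$ and take real parts. This gives
\[
\E_n(\chi_jf_n,\chi_jf_n)\le\int|\chi_j'|^2dm+4|\alpha|\int b\,dm,
\]
so $f_n\in\HH_n$ by Fatou's lemma. We may now test with
$g=(f_1,\dots,f_N,0,\dots)$. Summation by parts gives
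\[
\E(g,g)+i\alpha\B(g,g)=i\alpha\int b\,(\bar f_1+f_{N+1}\bar f_N)\,dm.
\]
Since $\B(g,g)$ is real, $\E(g,g)\le2|\alpha|\int b\,dm$ for all $N$. The
claim follows.

By density, \eqref{rec} says that $\E(f,g)+i\alpha\B(f,g)=i\alpha\ell(g)$ for
all $g\in\HH$. Thus $f=i\alpha(1+i\alpha S)^{-1}h$, and
\[
\lambda(\alpha)=\alpha\operatorname{Im}\int bf_1\,dm
=\alpha\operatorname{Im}\E(f,h)
=\alpha\operatorname{Im}\int\frac{i\alpha}{1+i\alpha a}\,\vartheta(da).
\]
This is \eqref{formula}.
\end{proof}

\begin{cor}\label{alphac}
There is exactly one $\alpha_c>0$ with $\lambda(\alpha_c)=1/2$, and
$69<\alpha_c<800$. The sign of $\lambda(\alpha)-1/2$ is that of
$|\alpha|-\alpha_c$.
\end{cor}
\begin{proof}
It suffices to show $\lambda(69)<1/2<\lambda(800)$. In the variable $s=r^2/4$
we have $dm=e^{-s}ds$ and $b=k(s)/(8\pi s)$. Direct integration gives
\begin{gather*}
\int_0^\infty\frac{k^2}{s}e^{-s}ds=\log\frac43-\frac29,\qquad
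\int_0^\infty k^2e^{-s}ds=\frac7{54},\\
\int_0^\infty\frac{k}{\sqrt s}\,e^{-s}ds
=\sqrt\pi\Big(1-\frac{5\sqrt2}8\Big).
\end{gather*}
By \eqref{formula} and \eqref{bounds},
$\lambda(\alpha)\le\alpha^2\E(h,h)\le(\alpha/8\pi)^2(\log\frac43-\frac29)$.
For $\alpha=69$ this is less than $0.494$.

Next, $\lambda(\alpha)=\alpha^2\E((1+\alpha^2S^2)^{-1}h,h)$. So for $g\ne0$
the Cauchy--Schwarz inequality gives
\begin{gather*}
\lambda(\alpha)\ge\frac{|\ell(g)|^2}{\alpha^{-2}\E(g,g)+\E(Sg,Sg)},\\
\E(Sg,Sg)=\sup_{\E(f,f)=1}|\B(g,f)|^2
\le\sum_{n\ge1}\int\frac{b^2r^2}{4n}\,|2g_n-g_{n+1}-g_{n-1}|^2dm .
\end{gather*}
Take $g_n=c_nr/2$ with $(c_n)=(2,3,3,2,1,0,\dots)$. The numbers
$2c_n-c_{n+1}-c_{n-1}$ are $1,1,1,0,0,-1,0,\dots$, so
$\E(Sg,Sg)\le(8\pi)^{-2}\cdot\frac7{27}$. Also
$\E(g,g)=\sum c_n^2(n+\frac1{4n})=73.175$. Therefore
\[
\lambda(800)\ge\frac{4\pi(1-5\sqrt2/8)^2}{73.175\,(\pi/100)^2+7/27}
>\frac{0.169}{0.332}>\frac12.\qedhere
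\]
\end{proof}

\section{Drifts with an Oseen profile at the starting point}\label{s4}
We return to general $U$ satisfying {\bf (H1)}. We always take $M$ so large
that $\alpha v$ satisfies {\bf (H1)} too, and we fix $R_1$ with
$|\alpha\nabla v|\le1/8$ outside $B_{R_1}$. We shall use the following
condition.

\medskip
{\bf (H2)} $U(\tau,\cdot)\to\alpha v$ in $C^1_{loc}(\R^2)$ as
$\tau\to-\infty$.

\subsection{Noncritical circulation}
\begin{lemma}\label{drift}
Let $|\alpha|\ne\alpha_c$, let $\iota$ be the sign of $|\alpha|-\alpha_c$, and
let $c_0$ be as in Lemma \ref{corr}. There are positive constants
$T,R',\varepsilon,\delta,C$ and $p\in(0,\frac12)$, depending only on $\alpha$
and $M$, with the following property. Suppose that
\begin{equation}\label{close}
|U-\alpha v|+|\nabla U-\alpha\nabla v|\le\varepsilon
\quad\text{on }[\sigma,\sigma+T]\times B_{R'}.
\end{equation}
For a two-point motion put $V:=\exp\big(p(\iota Y+2c_0|\xi|)\big)$. Then:
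\begin{itemize}
\item[(i)] $\EE[V_{\sigma+T}\,|\,\F_\sigma]\le(1-\frac p2)V_\sigma$ on
$\{D_\sigma\le\delta\}$;
\item[(ii)] if $\iota=1$, then
$\EE[V_{\sigma+T}\,|\,\F_\sigma]\le(1-\frac p2)V_\sigma+C$ everywhere.
\end{itemize}
\end{lemma}
\begin{proof}
All expectations are conditional on $\F_\sigma$. By Corollary \ref{alphac},
$\iota\Lambda=|\Lambda|>0$. Put $c_1:=2c_0(2M+2)$. Choose $T\ge2$ with
$|\Lambda|T\ge c_0+c_1+2$, and then $R$ with $c_0R\ge LT+c_1+1$. Write
$N=N_{\sigma,\sigma+T}$. By \eqref{growth},
$V_{\sigma+T}\le V_\sigma e^{p\Theta}$, where
\[
\Theta:=\iota(Y_{\sigma+T}-Y_\sigma)-c_0\min(|\xi_\sigma|,R)+2c_0(2M+|N|).
\]
If $|\xi_\sigma|>R$, then $\EE\Theta\le LT-c_0R+c_1\le-1$. If
$|\xi_\sigma|\le R$ and $D_\sigma\le\delta$, then Lemmas \ref{lin} and
\ref{corr}(i) give
\[
\EE\Theta\le-|\Lambda|T+c_0+c_1+c(M,T)\Big(\delta+\varepsilon
+4M\,\PP\big(\sup_{[\sigma,\sigma+T]}|\xi|\ge R'\big)\Big).
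\]
By \eqref{growth}, the last probability tends to $0$ as $R'\to\infty$,
uniformly in $\sigma$, $U$ and $|\xi_\sigma|\le R$. We can therefore fix
$R',\delta,\varepsilon$ such that $\EE\Theta\le-1$ in this case as well. Since
$|\Theta|\le c(1+|N|)$, we get
$\EE e^{p\Theta}\le1-p+cp^2\le1-p/2$ for small $p$. This proves (i).

If $\iota=1$ and $D_\sigma>\delta$, then \eqref{growth} and \eqref{Ylip} give
\[
\EE V_{\sigma+T}\le c\,e^{pY_\sigma+pc_0|\xi_\sigma|}
\le c\,\delta^{-p/2}V_\sigma^{1/2}\le\tfrac12V_\sigma+C.
\]
Together with (i), this proves (ii).
\end{proof}

\begin{prop}\label{noncrit}
Assume {\bf (H1)} and {\bf (H2)}.
\begin{itemize}
\item[(i)] If $|\alpha|<\alpha_c$, then \eqref{SDE} is strongly solvable.
\item[(ii)] If $|\alpha|>\alpha_c$, then for every $\tau$ the measure
$\kappa_\tau$ a.s.\ has no atoms.
\end{itemize}
\end{prop}
\begin{proof}
By {\bf (H2)} there is $\tau_0$ such that \eqref{close} holds whenever
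$\sigma+T\le\tau_0$. Put $\tau_j:=\tau_0-jT$.

(i) Let $X,X'$ be solutions on one filtered space with the same $W$. If they
agree at one positive time, they agree at all times, because the flow is
injective. Put $V=D^pe^{2pc_0|\xi|}$, which vanishes if $X=X'$, and
$Z_j:=\min(V_{\tau_j},\delta^p)$. Since $V<\delta^p$ implies $D<\delta$, Lemma
\ref{drift}(i) gives $\EE[Z_{j-1}\,|\,\F_{\tau_j}]\le Z_j$. This bounded
backward supermartingale converges a.s.\ as $j\to\infty$, and
$\EE Z_0\le\EE\lim_jZ_j$. It remains to show that $\liminf_jZ_j=0$ a.s.

Fix $n\ge1$. Let $E_j$ be the event that $|\eta_{\tau_j}|<1$ and
\[
R_1+2M<|\eta_\tau|<R_1+2M+1\quad\text{for }\tau\in[\tau_j-1-n,\tau_j-1].
\]
Its probability is positive and does not depend on $j$. Since $\eta$ is
mixing, infinitely many $E_j$ occur a.s. On $E_j$ and during the above
interval, \eqref{tube} shows that the segment $[\xi_\tau,\xi'_\tau]$ lies in
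$\{R_1\le|y|\le R_1+4M+1\}$. There $|\nabla U|\le1/4$ for large $j$, by
{\bf (H2)}. So \eqref{tube} and \eqref{Ylip} yield
$D_{\tau_j}\le4Me^{L-n/4}$ and $|\xi_{\tau_j}|\le2M+1$. Hence
$\liminf_jZ_j\le ce^{-pn/4}$ a.s., and $n$ was arbitrary. Thus $Z_0=0$ and
$X=X'$.

(ii) By Lemma \ref{pull}, \eqref{tube}, $2p<1$ and the Cauchy--Schwarz
inequality, the $\PP^{\tau_j}$-expectation of $V_{\tau_j}$ is bounded in $j$.
By Lemma \ref{drift}(ii), so is the $\PP^{\tau_j}$-expectation of
$V_{\tau_0}\ge D_{\tau_0}^{-p}$. Lemma \ref{pull} now gives
\[
\EE\big[(\kappa_{\tau_0}\otimes\kappa_{\tau_0})\{|y-y'|<a\}\big]\le ca^p,
\qquad a>0.
\]
So $\kappa_{\tau_0}$ a.s.\ has no atoms. Every $\kappa_\tau$ is the image of
$\kappa_{\tau_0}$ under a homeomorphism determined by $W$.
\end{proof}

\subsection{Critical circulation}
\begin{prop}\label{crit}
If $U\equiv\alpha v$ and $|\alpha|=\alpha_c$, then \eqref{SDE} is strongly
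solvable.
\end{prop}
\begin{proof}
Suppose not. Let $X,X'$ be conditionally independent copies of the solution
given $W$. They solve \eqref{SDE} with respect to a common filtration
\cite[Section 5.3.D]{KS}. By Remark \ref{YW}, $\PP(X\ne X')>0$. The equation
is invariant under Brownian scaling around $x$, so $(\xi,\xi')$ is stationary
by Proposition \ref{weak}. The event $\{X\ne X'\}$ is shift invariant and
belongs to every $\F_\tau$; in particular it is independent of $W$.
Conditioning on it, we obtain a stationary two-point motion whose components
satisfy \eqref{tube}.

Put $G_n:=Y_n-\psi(\xi_n,w_n)$ for $n\in\Z$. Since $\Lambda=0$, Lemma
\ref{corr}(ii), (iii) and Lemma \ref{lin} with $\varepsilon_*=0$ give
\begin{equation}\label{almost}
\big|\EE[G_{n+1}-G_n\,|\,\F_n]\big|\le cD_n .
\end{equation}
By \eqref{growth}, we can choose $R\ge\max(R_1,2M+1)$ such that
$\EE[e^{|\xi_{n+1}|}\,|\,\F_n]\le e^{-2L}e^{|\xi_n|}$ on $\{|\xi_n|>R\}$.
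From now on we condition on $\{|\xi_0|\le R\}$, which has positive
probability. Let $\hat n:=\min\{n\ge1:|\xi_n|\le R\}$. By the choice of $R$,
\[
\PP(\hat n>n\,|\,\F_0)\le ce^{-2Ln}.
\]
The first return map of a measure preserving transformation preserves the
conditioned measure. Hence $G_{\hat n}$ and $G_0$ have the same law. Both are
bounded below by a constant $g_*$, because $D\le4M$ and $\psi$ is bounded for
$|y|\le R$.

The increment $\Delta:=G_{\hat n}-G_0$ satisfies $|\Delta|\le L\hat n+c$. We
claim that for some $c_2,c_3>0$,
\begin{equation}\label{incr}
\big|\EE[\Delta\,|\,\F_0]\big|\le c_2e^{-G_0},\qquad
\PP(\Delta\ge1\,|\,\F_0)\ge c_3 .
\end{equation}
Summing \eqref{almost} up to $\hat n\wedge n$ gives
\[
\big|\EE[G_{\hat n\wedge n}-G_0\,|\,\F_0]\big|
\le cD_0\sum_{j\ge0}e^{Lj}\,\PP(\hat n>j\,|\,\F_0)\le c_2e^{-G_0}.
\]
We may let $n\to\infty$, since $|G_n-G_0|\le Ln+c(1+|\xi_n|)$, the conditional
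second moments of $\xi_n$ are bounded, and $\hat n$ has exponential tails.
For the second bound, consider the event that $|\eta_\tau|>R+2M$ for
$\tau\in[1,n]$ and $|\eta_{n+1}|<1$. As $|\eta_0|\le R+2M$, its conditional
probability is bounded below for each fixed $n$. On this event $\hat n=n+1$,
and \eqref{Ylip} gives $\Delta\ge(n-1)/4-2L-c$. A large $n$ proves
\eqref{incr}.

Let $f(g):=g+e^{-g/2}$. Then
\[
f(g+\Delta)-f(g)=\big(1-\tfrac12e^{-g/2}\big)\Delta
+e^{-g/2}\big(e^{-\Delta/2}-1+\tfrac12\Delta\big).
\]
The last bracket is nonnegative, and it is at least $1/10$ if $\Delta\ge1$.
By \eqref{incr}, there is $g_0\ge\max(0,g_*)$ such that
$\EE[f(G_{\hat n})-f(G_0)\,|\,\F_0]>0$ on $\{G_0\ge g_0\}$. Increase $g_0$ so
that $f\le f(g_0)$ on $[g_*,g_0]$, and put $\tilde f(g):=f(\max(g,g_0))$. This
function is Lipschitz, it dominates $f$ on $[g_*,\infty)$, and its minimum is
$f(g_0)$. Consequently
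\[
\EE[\tilde f(G_{\hat n})-\tilde f(G_0)\,|\,\F_0]\ge0,
\]
with strict inequality on $\{G_0\ge g_0\}$. On the other hand, this difference
has mean zero. Indeed, that is true for $\min(\tilde f,j)$ by equality of the
laws, and dominated convergence applies as $j\to\infty$. So $G_0<g_0$ a.s. By
the second bound in \eqref{incr}, the essential supremum of $G_{\hat n}$ then
exceeds that of $G_0$. This contradicts the equality of their laws.
\end{proof}

\section{Measures as initial vorticity}\label{s5}
We use the following facts about \eqref{NS} with $\nu=1$. By
\cite[Theorems 1.1 and 1.2]{GG}, there is exactly one
$\omega\in C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$, converges
vaguely to $\mu$ as $t\to0$, and satisfies
\begin{equation}\label{mild}
\omega(t)=e^{(t-s)\Delta}\omega(s)
-\int_s^t\nabla\cdot e^{(t-t')\Delta}(u\omega)(t')\,dt',\qquad0<s<t.
\end{equation}
It is smooth and $\|\omega(t)\|_1\le\|\mu\|$. If $\mu$ is a probability
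measure, then $\omega(t)$ is a probability density \cite[Section 3]{GG}. By
\cite{CL} (see also \cite[Sections 2.1 and 3]{GG}), $t\|\omega(t)\|_\infty$
and $\sqrt t\,\|u(t)\|_\infty$ are bounded in terms of $\|\mu\|$.

\subsection{The equation from a given point}
\begin{lemma}\label{blowup}
For every $x\in\R^2$, the field
$U(\tau,y):=e^{\tau/2}u(e^\tau,x+e^{\tau/2}y)$ satisfies {\bf (H1)}, with $M$
depending only on $\|\mu\|$, and {\bf (H2)} with $\alpha=\mu(\{x\})$.
\end{lemma}
\begin{proof}
We use the scaling argument that \cite{Ca} applies for $t\to\infty$. The
function $\omega^\varepsilon(t,y)
:=\varepsilon^2\omega(\varepsilon^2t,x+\varepsilon y)$ solves \eqref{NS}. Its
datum $\mu^\varepsilon$ is the image of $\mu$ under
$y\mapsto(y-x)/\varepsilon$, and its velocity satisfies
$u^\varepsilon(1,\cdot)=U(2\log\varepsilon,\cdot)$. We have
$\|\mu^\varepsilon\|=\|\mu\|$, and $\mu^\varepsilon\to\alpha\delta_0$ vaguely
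as $\varepsilon\to0$.

On compact time intervals in $(0,\infty)$, the functions $\omega^\varepsilon$
and $u^\varepsilon$ are bounded uniformly in $\varepsilon>0$. By interior
parabolic $L^q$-estimates, $\omega^\varepsilon$ and $\nabla\omega^\varepsilon$
are uniformly bounded and H\"older continuous there. With the $L^1$-bound,
Schauder's estimate for $K*\omega^\varepsilon$ bounds $u^\varepsilon(1,\cdot)$
in $C_b^2(\R^2)$. This gives {\bf (H1)}.

Any sequence $\varepsilon\to0$ has a subsequence along which
$\omega^\varepsilon\to\omega^0$ locally uniformly, with
$\|\omega^0(t)\|_1\le\|\mu\|$. Since $K$ is locally integrable and vanishes at
infinity, $u^\varepsilon\to K*\omega^0$ locally uniformly. By bounded
convergence $\omega^0$ satisfies \eqref{mild}, which implies
$\omega^0\in C((0,\infty);L^1\cap L^\infty)$. For $\phi\in C_0^\infty(\R^2)$,
\[
\Big|\int\phi\,\omega^\varepsilon(t)\,dy-\int\phi\,d\mu^\varepsilon\Big|
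\le\|\mu\|\big(t\|\Delta\phi\|_\infty+2M\sqrt t\,\|\nabla\phi\|_\infty\big).
\]
So $\omega^0$ has datum $\alpha\delta_0$. By uniqueness
$K*\omega^0(1)=\alpha v$. The $C^2$-bound turns the convergence of
$u^\varepsilon(1,\cdot)$ into {\bf (H2)}.
\end{proof}

\begin{thm}\label{main}
Let $\nu>0$, let $\mu$ be a finite signed measure, and let $u$ be the velocity
in \eqref{NS}. For every $x\in\R^2$, equation \eqref{SDE} has a weak solution
that is unique in law. With $\alpha_c$ from Corollary \ref{alphac}:
\begin{itemize}
\item[(i)] If $|\mu(\{x\})|<\alpha_c\nu$, the solution is strong and pathwise
unique.
\item[(ii)] If $|\mu(\{x\})|>\alpha_c\nu$, there is no strong solution and
pathwise uniqueness fails. For every $t>0$, the conditional law of $X_t$ given
$W$ a.s.\ has no atoms.
\item[(iii)] If $\mu=\Gamma\delta_x$, then \eqref{SDE} is strongly solvable if
and only if $|\Gamma|\le\alpha_c\nu$.
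\end{itemize}
\end{thm}
\begin{proof}
Combine Lemma \ref{blowup} with Propositions \ref{weak}, \ref{noncrit} and
\ref{crit} and Remark \ref{YW}.
\end{proof}

The strict inequality in (i) is necessary for general measures.

\begin{prop}\label{rings}
There is a finite positive measure $\mu$ with $\mu(\{0\})=\alpha_c\nu$ for
which \eqref{SDE} with $x=0$ is not strongly solvable.
\end{prop}
\begin{proof}
Let $\gamma_r$ be the uniform probability measure on $\partial B_r$. We take
$\mu=\alpha_c\delta_0+\sum_{n\ge1}2^{-n}\gamma_{r_n}$, with radii
$1=r_0>r_1>\cdots$ to be chosen. As $\mu$ is radial,
$\omega(t)=e^{t\Delta}\mu$ and
\[
U(\tau,\cdot)=\alpha_cv+\sum_{n\ge1}2^{-n}\,v*\gamma_{r_ne^{-\tau/2}}.
\]
Put $\alpha_n:=\alpha_c+2^{1-n}$. One constant $M$, independent of the radii,
serves for $U$ and all $\alpha_nv$. Let $T_n,p_n,C_n$ and $V^n$ be given by
Lemma \ref{drift} for $\alpha_n$. In $C^1_{loc}$, $v*\gamma_r$ tends to $v$ as
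$r\to0$ and to $0$ as $r\to\infty$. So there is $l_n>0$, independent of the
radii, such that \eqref{close} holds for $\alpha_n$ throughout
\[
[s_n,t_n]:=[\,2\log r_n+l_n,\ 2\log r_{n-1}-l_n\,].
\]
We fix the radii by requiring $t_n-s_n=k_nT_n$, for integers $k_n$ chosen
below. The gaps $s_n-t_{n+1}=l_n+l_{n+1}$ do not depend on this choice.

Choose $y_n\ge n$ with $(1+2C_n/p_n)e^{-p_ny_n}\le2^{-n-2}$. By \eqref{tube},
there is $\hat R_n$, depending only on $n$ and $M$, with
$\rho_\tau(|y|>\hat R_n)\le2^{-n-2}$ for all $\tau$. On the event
$\{Y_{t_{n+1}}\le y_{n+1},\,|\xi_{s_n}|\le\hat R_n\}$, \eqref{Ylip} bounds
$V^n_{s_n}$ by a constant independent of the radii. By Lemma \ref{drift}(ii),
we can take $k_n$ so large that
$\EE[V^n_{t_n}\,|\,\F_{s_n}]\le1+2C_n/p_n$ on this event. For $N>n$, Markov's
inequality then gives
\[
\PP^{t_N}(Y_{t_n}>y_n)\le\PP^{t_N}(Y_{t_{n+1}}>y_{n+1})+2^{-n-1}.
\]
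Summing over $n$ and using Lemma \ref{pull}, we get
$\PP^{t_N}(Y_{t_1}>y_1)\le ce^{-y_N}+1/2$. By Lemma \ref{pull} again,
$\EE[(\kappa_{t_1}\otimes\kappa_{t_1})\{|y-y'|<e^{-y_1}\}]\le1/2$. So
$\kappa_{t_1}$ is not a.s.\ a Dirac measure.
\end{proof}

\subsection{The McKean--Vlasov equation}
Let $\mu$ be a probability measure. Solutions of \eqref{MV} are understood in
the class in which $X_t$ has a density $q(t)$ for $t>0$, with
$\|q(t)\|_\infty$ locally bounded on $(0,\infty)$. No bound is imposed as
$t\to0$. A solution is strong if it is adapted to the augmented filtration of
$(X_0,W)$.

\begin{thm}\label{mainMV}
For every $\nu>0$ and every probability measure $\mu$, equation \eqref{MV} has
a weak solution that is unique in law, and $q=\omega$. Put
$a(\mu):=\max_x\mu(\{x\})$.
\begin{itemize}
\item[(i)] If $a(\mu)<\alpha_c\nu$, the solution is strong and pathwise
unique.
\item[(ii)] If $a(\mu)>\alpha_c\nu$, there is no strong solution and pathwise
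uniqueness fails.
\item[(iii)] If $\mu$ is a Dirac measure, strong existence and pathwise
uniqueness hold if and only if $\nu\ge1/\alpha_c$.
\end{itemize}
\end{thm}
\begin{proof}
Let $X$ solve \eqref{MV}. Then $K*q$ is bounded on compact time intervals in
$(0,\infty)$. It\^o's formula for $(e^{(t-t')\Delta}\phi)(X_{t'})$, with
$\phi\in C_0^\infty(\R^2)$, shows that $q$ satisfies \eqref{mild}. Hence
$q\in C((0,\infty);L^1\cap L^\infty)$. Path continuity gives $q(t)\to\mu$, so
$q=\omega$. Thus $X$ solves the linear equation \eqref{SDE} with initial law
$\mu$.

For the converse, start the linear equation at time $1/n$ from the law
$\omega(1/n)\,dy$, and extend the path constantly to $[0,1/n]$. For
$t\ge1/n$ the drift is bounded and Lipschitz, so uniqueness for the
Fokker--Planck equation shows that the marginal densities are $\omega(t)$. The
tightness argument of Proposition \ref{weak} yields a solution of \eqref{SDE}
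with initial law $\mu$ and marginals $\omega(t)$. Conditioning on $X_0$ and
using Proposition \ref{weak}, we see that all solutions of \eqref{SDE} with
this initial law have the same law. They are therefore exactly the solutions
of \eqref{MV}.

In case (i), Theorem \ref{main}(i) gives pathwise uniqueness from every point.
Conditioning on $X_0$ gives pathwise uniqueness for the initial law $\mu$, and
the Yamada--Watanabe theorem gives a strong solution. In case (ii), choose $x$
with $\mu(\{x\})>\alpha_c\nu$. A strong solution, conditioned on $\{X_0=x\}$,
would contradict Theorem \ref{main}(ii). Pathwise uniqueness then fails by the
Yamada--Watanabe theorem. Statement (iii) is Theorem \ref{main}(iii) with
$\Gamma=1$.
\end{proof}

\end{document}
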